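\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\F}{\mathcal F}
\newcommand{\Hs}{\mathcal H}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Liftings into free spaces over small Cantor sets]{Liftings and approximation properties for Lipschitz-free spaces over small Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every non-zero separable Banach space $X$ contains a Cantor set $K$ such that $X$ is isometric to a $1$-complemented subspace of the Lipschitz-free space $\F(K)$, and we determine how small $K$ can be. If $X$ is the dual of a subspace of $c_0$, then $K$ can be taken purely $1$-unrectifiable, with constant $1+\eps$. This identifies the complemented subspaces of Schur free spaces over compact sets. We also construct a Cantor set $(K,d)$ such that $\F(K,d^\alpha)$ and $\lip_0(K,d^\alpha)$ fail the approximation property for every $\alpha\in(0,1]$. In the other direction, the free space over a compact space of Hausdorff dimension $s<\infty$ has the $(1+2s)$-bounded approximation property. This gives the exact range of Hausdorff measures for which the sets in our lifting theorems can be null.
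\end{abstract}

\maketitle

\section{Introduction}

Let $(M,d)$ be a metric space with a base point $0$, and let $\Lip_0(M)$ be the space of real Lipschitz functions on $M$ with $f(0)=0$, normed by the Lipschitz constant. The evaluations $\delta(x)$, $x\in M$, span a predual $\F(M)$ of $\Lip_0(M)$, called the \emph{Lipschitz-free space} over $M$ (see \cite{GK,K,W}). When $0\in M\subset X$ for a real Banach space $X$, the \emph{barycenter map} $\beta:\F(M)\to X$ is the linear contraction given by $\beta\delta(x)=x$. A \emph{lifting} is a bounded linear map $R:X\to\F(M)$ with $\beta R=Id_X$. It satisfies $\|Rx\|\ge\|x\|$, and $R\beta$ is a projection onto $R(X)$ of norm at most $\|R\|$. G.~Godefroy and N.~Kalton \cite{GK} found an isometric lifting when $M=X$ is separable, and G.~Godefroy and N.~Ozawa \cite{GO} observed that a compact convex set $M$ is enough. P.~H\'ajek, G.~Lancien and E.~Perneck\'a \cite[Theorem 2.1]{HLP} then obtained, for each $\eps>0$, a lifting of norm at most $1+\eps$ over a \emph{Cantor set}, that is, a set homeomorphic to $\{0,1\}^\N$.

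A Banach space has the approximation property (AP) if its identity is a limit of finite rank operators, uniformly on compact sets. It has the $\lambda$-bounded approximation property ($\lambda$-BAP) if these operators can be taken of norm at most $\lambda$. The BAP means the $\lambda$-BAP for some $\lambda$, and the $1$-BAP is called the MAP. The liftings of \cite{GO,HLP} produce compact sets whose free spaces fail the AP. On the other hand, $\F(M)$ has the BAP if $M$ is doubling \cite{LP}, and the MAP if $M$ is countable and compact \cite{Da} or is a generic Cantor set \cite{T}. For non-compact spaces, it was shown very recently that $X$ has the AP if and only if $\F(X)$ has it \cite{J}, and that the free space over a countable uniformly discrete space may fail the BAP \cite{O}.

In section \ref{Cantor} we remove the $\eps$ from the theorem of \cite{HLP}, with a Cantor set which is null for any prescribed Hausdorff measure of infinite-dimensional type. We also get a continuum of Cantor sets with pairwise non-isomorphic free spaces, where \cite{HLP} gives $\aleph_1$. This answers \cite[Problem 3.9]{S}.

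The sets of \cite{GO,HLP}, like those of section \ref{Cantor}, contain bi-Lipschitz copies of compact subsets of $\R$ of positive measure. A metric space without such subsets is called \emph{purely $1$-unrectifiable}. The main examples are the \emph{snowflakes} $M^\alpha=(M,d^\alpha)$, $0<\alpha<1$. Put
$$\Lip(f,t)=\sup\Big\{\frac{|f(x)-f(y)|}{d(x,y)}:\ 0<d(x,y)\le t\Big\},$$
and let $\lip_0(M)$ be the space of all $f\in\Lip_0(M)$ with $\lim_{t\to0}\Lip(f,t)=0$. R.~Aliaga, C.~Gartland, C.~Petitjean and A.~Proch\'azka \cite{AGPP} proved that for a compact metric space $K$ the following are equivalent:
\begin{itemize}
\item $K$ is purely $1$-unrectifiable;
\item $d(x,y)=\sup\{f(x)-f(y):\ f\in B_{\lip_0(K)}\}$ for all $x,y\in K$;
\item $\F(K)$ is canonically isometric to $\lip_0(K)^*$;
\item $\F(K)$ has the Schur property (weakly null sequences are norm null).
\end{itemize}
Whether such free spaces always have the AP, in particular over compact snowflakes, is a question going back to N.~Weaver and N.~Kalton (see \cite{W,K} and the survey \cite{G}). To our knowledge it had remained open.

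In section \ref{Schur} we construct liftings over purely $1$-unrectifiable Cantor sets for all duals of subspaces of $c_0$. Up to passing to complemented subspaces, no other spaces can occur. In section \ref{snow} we exhibit one Cantor set $K$ such that $\F(K^\alpha)$ fails the AP for all $\alpha\in(0,1]$. Finally, in section \ref{dim} we prove that compact spaces of finite Hausdorff dimension have free spaces with the BAP. Hence the Hausdorff measure condition of sections \ref{Cantor} and \ref{Schur} is optimal. We do not settle the question of \cite{GP}, whether $\F(X)$ is \emph{isomorphic} to a free space over a compact set for every separable $X$.

\section{Isometric liftings over Cantor sets}\label{Cantor}

A \emph{dimension function} is a continuous increasing map $\varphi:[0,\infty)\to[0,\infty)$ with $\varphi(0)=0$, and $\Hs^\varphi$ denotes the associated Hausdorff measure. We call $\varphi$ \emph{rapid} if $\liminf_{t\to0}t^{-s}\varphi(t)=0$ for every $s>0$. For instance, we may have $\varphi(t)=t^{\log\log(1/t)}$ near $0$.

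\begin{Theorem}\label{iso}
Let $X\ne\{0\}$ be a separable Banach space and $\varphi$ a rapid dimension function. There exist a Cantor set $K\subset X$ with $0\in K$ and $\Hs^\varphi(K)=0$, and a linear isometry $R:X\to\F(K)$ with $\beta R=Id_X$. In particular, $X$ is isometric to a $1$-complemented subspace of $\F(K)$.
\end{Theorem}

The size of $K$ is controlled by the following lemma.

\begin{Lemma}\label{thin}
Let $(E_n)_{n\ge1}$ be finite-dimensional subspaces of $X$ and let $\varphi$ be rapid. There are $r_n>0$ with $\sum r_n\le1$ such that the set $\{\sum_n x_n:\ x_n\in r_nB_{E_n}\}$ is $\Hs^\varphi$-null.
\end{Lemma}

\begin{proof}
Let $D_n=\dim(E_1+\dots+E_n)$. Pick $t_n\in(0,1/n]$ with $(12/t_n)^{D_n}\varphi(t_n)\le1/n$, and put $r_k=2^{-k}\min\{1,t_1/4,\dots,t_{k-1}/4\}$. The unit ball of $E_1+\dots+E_n$ is covered by at most $(12/t_n)^{D_n}$ balls of radius $t_n/4$, and $\sum_{k>n}r_k\le t_n/4$. So our set is covered by at most $(12/t_n)^{D_n}$ sets of diameter at most $t_n$.
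\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
As in \cite{HLP}, we use a product of Cantor sets of positive measure. Instead of comparing it with the cube of \cite{GK}, we integrate derivatives over this product only.

Let $I=\N$, or $I=\{1,\dots,\dim X\}$ if $\dim X<\infty$. Take a biorthogonal system $(x_n,x_n^*)_{n\in I}$ such that $\spn\{x_n\}$ is dense in $X$. We rescale it so that $\|x_n\|\le r_n$, where $(r_n)$ is given by Lemma \ref{thin} for $E_n=\R x_n$ (and $E_n=\{0\}$ if $n\notin I$). Fix a Cantor set $C\subset[0,1]$ which contains $0$ and $1$ and has Lebesgue measure $c>0$. Let $(a_j,b_j)$, $j\ge1$, be the components of $[0,1]\setminus C$. The map $\pi(t)=\sum t_nx_n$ is continuous and injective on $C^I$. Thus $K=\pi(C^I)$ is an $\Hs^\varphi$-null Cantor set.

For $t\in C^I$ and $n\in I$, write $y=\pi(t)-t_nx_n$ and set
$$\gamma_n(t)=\delta(y+x_n)-\delta(y)-\sum_j\big(\delta(y+b_jx_n)-\delta(y+a_jx_n)\big).$$
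All these points belong to $K$ and the series converges uniformly. So $\gamma_n:C^I\to\F(K)$ is continuous, and $\beta\gamma_n(t)=cx_n$. Let $\mu$ be the product on $C^I$ of the normalized Lebesgue measures of $C$. Define $R$ on $\spn\{x_n\}$ by linearity and
$$Rx_n=\frac1c\int_{C^I}\gamma_n\,d\mu.$$
Then $\beta Rx=x$ on this span.

Let $f\in\Lip_0(K)$ have norm one, and extend it to a $1$-Lipschitz function on $X$. With $y$ as above, the fundamental theorem of calculus gives
\begin{equation}\label{ftc}
\langle f,\gamma_n(t)\rangle=\int_C\frac{d}{du}f(y+ux_n)\,du .
\end{equation}
Let $x=\sum_{n\le N}\alpha_nx_n$. Split $t=(t',t'')$ with $t'\in C^N$, and $\mu=\mu'\otimes\mu''$ accordingly. For fixed $t''$, the function $g(v)=f(v+\sum_{k>N}t_kx_k)$ is $1$-Lipschitz on $\spn\{x_1,\dots,x_N\}$. Since $\mu'$ is absolutely continuous, Rademacher's theorem shows that $g$ is differentiable at $\sum_{k\le N}t_kx_k$ for $\mu'$-almost every $t'$. By \eqref{ftc} and Fubini's theorem,
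$$\sum_{n\le N}\frac{\alpha_n}{c}\int_{C^N}\langle f,\gamma_n(t',t'')\rangle\,d\mu'(t')
=\int_{C^N}\Big\langle\nabla g\Big(\sum_{k\le N}t_kx_k\Big),x\Big\rangle\,d\mu'(t').$$
The right-hand side is at most $\|x\|$. Integrating in $t''$, we get $\langle f,Rx\rangle\le\|x\|$. Hence $R$ extends to a lifting of norm one, and such a lifting is an isometry.
\end{proof}

The next corollary rests on the argument of W.~B.~Johnson and A.~Szankowski \cite{JS}. We reproduce it because we need more than the statement of their theorem.

\begin{Corollary}
There is a family of Cantor sets, of the cardinality of the continuum, whose free spaces are pairwise non-isomorphic.
\end{Corollary}

\begin{proof}
For $1<p<2$, let $X_p$ be a subspace of $\ell_p$ failing the compact approximation property \cite[Theorem 1.g.4]{LT2}, and let $K_p\subset X_p$ be given by Theorem \ref{iso}. It is enough to show that a separable space $W$ contains complemented copies of only countably many $X_p$. Indeed, each isomorphism class then contains only countably many $\F(K_p)$.

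Assume the contrary. Then there is $N$ such that, for uncountably many $p$, there are $i_p:X_p\to W$ and $q_p:W\to X_p$ of norm at most $N$ with $q_pi_p=Id$. For each such $p$ there are integers $k,m$ and vectors $x_{p,1},\dots,x_{p,k}\in X_p$ such that $\max_j\|Tx_{p,j}-x_{p,j}\|>1/m$ for all compact operators $T$ on $X_p$ with $\|T\|\le N^4$. We may assume that $k$ and $m$ do not depend on $p$. As $W^k$ is separable, there are $p\ne p'$ for which all the vectors $w_j=i_px_{p,j}-i_{p'}x_{p',j}$ have norm at most $(mN(N^2+1))^{-1}$. By Pitt's theorem \cite[Theorem 2.1.4]{AK}, one of $q_pi_{p'}$ and $q_{p'}i_p$ is compact, hence so is $T=q_pi_{p'}q_{p'}i_p$. But $Tx_{p,j}-x_{p,j}=q_p(i_{p'}q_{p'}-Id)w_j$ has norm at most $1/m$, a contradiction.
\end{proof}

\section{Schur property and purely 1-unrectifiable Cantor sets}\label{Schur}

A space such as $c_0$ or $\ell_2$ cannot embed into the free space over a purely $1$-unrectifiable compact set, since that free space has the Schur property. The next theorem and its corollary say exactly which spaces embed complementably.

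\begin{Theorem}\label{pu}
Let $Y$ be an infinite-dimensional closed subspace of $c_0$ and $X=Y^*$. Let $\eps>0$ and let $\varphi$ be rapid. There exist a purely $1$-unrectifiable Cantor set $K\subset X$ with $0\in K$ and $\Hs^\varphi(K)=0$, and a lifting $R:X\to\F(K)$ with $\|R\|\le1+\eps$. Moreover, $Y$ is $(1+\eps)$-isomorphic to a $(1+\eps)$-complemented subspace of $\lip_0(K)$.
\end{Theorem}

\begin{Corollary}\label{char}
For a Banach space $Z$, the following are equivalent.

(i) $Z$ is isomorphic to a complemented subspace of $\F(K)$, for some compact metric space $K$ such that $\F(K)$ has the Schur property.

(ii) $Z$ is isomorphic to a complemented subspace of the dual of a subspace of $c_0$.

\noindent In (i), $K$ can be taken to be a Cantor set. In particular, there is a Cantor set whose free space is a dual Schur space failing the AP.
\end{Corollary}

\begin{proof}
Under (i), we have $\F(K)=\lip_0(K)^*$ by \cite{AGPP}, and $\lip_0(K)$ embeds into $c_0$ by \cite[Theorem 6.6]{K}. The converse follows from Theorem \ref{pu} and \cite{AGPP}. Finally, $c_0$ has a subspace failing the AP \cite{E,Dv}, and its dual fails the AP as well.
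\end{proof}

The proof of Theorem \ref{pu} has two ingredients. The first one holds in any Banach space. It gives a right inverse of $\beta$ over a sum of \emph{finite} sets, at the price of controlling its norm only on two consecutive blocks. We identify a finite Borel measure $\nu$ on $K$ with $\int\delta\,d\nu\in\F(K)$, and write $\|\nu\|_1$ for its total variation.

\begin{Proposition}\label{discrete}
Let $(E_n)_{n\ge1}$ be non-zero finite-dimensional subspaces of a Banach space $X$, with bounded projections $Q_n$ from $X$ onto $E_n$ such that $Q_nE_m=\{0\}$ for $m\ne n$. Let $\eta>0$ and $r_n>0$ with $\sum r_n<\infty$. Let $p_n$ be a Lipschitz probability density on $E_n$, with respect to a Lebesgue measure, supported in $r_nB_{E_n}$.

Then there are finite sets $S_n\subset2r_nB_{E_n}$ containing $0$ such that $K=\{\sum_n a_n:\ a_n\in S_n\}$ is a Cantor set, and there is a linear map $R$ from $\spn\bigcup_nE_n$ into the measures on $K$ of total mass zero, such that:

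(a) $\beta Rh=h$ for all $h$;

(b) $\|Rh\|_1\le\|\partial_hp_n\|_{L_1}$ for $h\in E_n$;

(c) $|\langle f,Rh\rangle|\le(1+\eta)\Lip(f,4r_n+4r_{n+1})\,\|h\|$ for $h\in E_n+E_{n+1}$ and $f\in\Lip_0(K)$.
\end{Proposition}

\begin{proof}
Since $E_n\oplus E_{n+1}$ is finite-dimensional, there is $M_n$ such that
$$\|\partial_h(p_n\otimes p_{n+1})\|_{L_1}\le M_n\|h\|\qquad(h\in E_n\oplus E_{n+1}).$$
Choose $s_n\in(0,r_n]$ with $M_n(s_n+s_{n+1})\le\eta$ for all $n$. Multilinear interpolation on a fine grid of $E_n$ provides a finite set $S_n\subset2r_nB_{E_n}$ containing $0$, and continuous functions $\phi_{n,a}\ge0$, $a\in S_n$, on $r_nB_{E_n}$ such that
$$\sum_a\phi_{n,a}(x)=1,\qquad\sum_a\phi_{n,a}(x)\,a=x,\qquad\phi_{n,a}(x)=0\ \text{ if }\|x-a\|>s_n.$$
In particular $S_n$ has at least two points. The sum map is continuous on $\prod_nS_n$, and it is injective thanks to the $Q_n$. So $K$ is a Cantor set, which we identify with $\prod_nS_n$.

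For $g\in L_1(r_nB_{E_n})$, let $J_ng$ be the measure on $S_n$ giving mass $\int g\phi_{n,a}$ to $a$. It has the same total mass and first moment as $g$, and $\|J_ng\|_1\le\|g\|_{L_1}$. Let $\nu_n=J_np_n$, a probability measure. For $h\in E_n$, put
$$Rh=\nu_1\otimes\dots\otimes\nu_{n-1}\otimes J_n(-\partial_hp_n)\otimes\nu_{n+1}\otimes\cdots,$$
and extend $R$ by linearity. Then (b) is clear. Moreover $\int\partial_hp_n=0$ and $-\int x\,\partial_hp_n(x)\,dx=h$, so $Rh$ has mass zero and (a) holds.

To prove (c), let $p=p_n\otimes p_{n+1}$ and $L=\Lip(f,4r_n+4r_{n+1})$. For $h=u+v$ with $u\in E_n$ and $v\in E_{n+1}$, we have $\partial_hp=\partial_up_n\otimes p_{n+1}+p_n\otimes\partial_vp_{n+1}$. Therefore $\langle f,Rh\rangle$ is the average of $-\int G_y\,\partial_hp$ over the points $y=\sum_{m\ne n,n+1}a_m$, with respect to $\bigotimes_{m\ne n,n+1}\nu_m$, where
$$G_y(x+x')=\sum_{a\in S_n}\sum_{b\in S_{n+1}}\phi_{n,a}(x)\,\phi_{n+1,b}(x')\,f(y+a+b).$$
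The function $w\mapsto f(y+w)$ is $L$-Lipschitz on $S_n+S_{n+1}$. Extend it to an $L$-Lipschitz function $g_y$ on $E_n\oplus E_{n+1}$. Then $|G_y-g_y|\le L(s_n+s_{n+1})$ on the support of $p$. An integration by parts gives
$$\Big|\int G_y\,\partial_hp\Big|\le\Big|\int p\,\partial_hg_y\Big|+L(s_n+s_{n+1})M_n\|h\|\le(1+\eta)L\|h\|.\qedhere$$
\end{proof}

The second ingredient shows that two consecutive blocks suffice in the dual of a subspace of $c_0$. It combines property $(m_1^*)$ of N.~Kalton and D.~Werner \cite{KW} with a blocking argument in the style of W.~B.~Johnson and M.~Zippin \cite{JZ}. Let $Y$ and $X$ be as in Theorem \ref{pu}. Since $X$ is separable, there is a biorthogonal system $(x_i,y_i)_{i\ge1}$ in $X\times Y$ such that $\spn\{x_i\}$ is dense in $X$ and $\spn\{y_i\}$ is dense in $Y$ \cite[Section 1.f]{LT1}. Put $P_mx=\sum_{i\le m}x(y_i)x_i$, with $P_0=0$.

\begin{Lemma}\label{block}
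For every $\eta>0$ there are integers $0=m_0<m_1<\cdots$ such that the spaces $E_n=\spn\{x_i:\ m_{n-1}<i\le m_n\}$ have the following property. For every $k$, each $x\in\spn\bigcup_{n\ge k}E_n$ is a finite sum $\sum_{n\ge k}h_n$ with $h_n\in E_n+E_{n+1}$ and $\sum\|h_n\|\le(1+\eta)\|x\|$.
\end{Lemma}

\begin{proof}
We claim that for all $m\ge1$ and $\theta>0$ there is $m'>m$ such that every $z\in X$ can be written
\begin{equation}\label{split}
z=a+b,\quad a\in\spn\{x_i:\ i\le m'\},\quad P_mb=0,\quad\|a\|+\|b\|\le(1+\theta)\|z\|.
\end{equation}
Otherwise, for each $k>m$ there is a unit vector $z_k$ for which this fails with $m'=k$. Let $\tilde z_k\in\ell_1$ be a norm one extension of $z_k$ to $c_0$. Along a subsequence, $\tilde z_k$ converges coordinatewise to some $\tilde z\in\ell_1$, and then $\|\tilde z\|+\|\tilde z_k-\tilde z\|\to1$. Restricting to $Y$, we see that $z_k$ converges weak$^*$ to some $z$, and that $\limsup(\|z\|+\|z_k-z\|)\le1$. Pick $w\in\spn\{x_i\}$ with $(1+\|P_m\|)\|z-w\|<\theta/3$, and set $a_k=w+P_m(z_k-w)$. Then $P_m(z_k-a_k)=0$. For large $k$ in the subsequence, we have $a_k\in\spn\{x_i:\ i\le k\}$ and $\|a_k-z\|<\theta/3$, so that $\|a_k\|+\|z_k-a_k\|\le1+\theta$. This contradiction proves the claim.

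Choose $\theta_n>0$ with $\prod(1+\theta_n)\le1+\eta$. Let $m_1=1$, and let $m_{n+1}$ be the integer $m'$ associated with $m_n$ and $\theta_n$. Consider $x\in E_k+\dots+E_N$. If $N\le k+1$, take $h_k=x$. If not, apply \eqref{split} to $x$ with $m=m_k$. Then $a\in E_k+E_{k+1}$ and $b\in E_{k+1}+\dots+E_N$. By induction on $N-k$, we get a decomposition with $\sum\|h_n\|\le\prod_{n\ge k}(1+\theta_n)\|x\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pu}]
Take $\eta>0$ with $(1+\eta)^2\le1+\eps$. Let $(E_n)$ be given by Lemma \ref{block}, and let $Q_n=P_{m_n}-P_{m_{n-1}}$. By Lemma \ref{thin} there is a summable sequence $(r_n)$ such that $\{\sum x_n:\ x_n\in2r_nB_{E_n}\}$ is $\Hs^\varphi$-null. Apply Proposition \ref{discrete} with any admissible densities $p_n$, and put $t_k=8\sup_{n\ge k}r_n$. By (c) and Lemma \ref{block}, for all $f\in\Lip_0(K)$,
\begin{equation}\label{tail}
|\langle f,Rx\rangle|\le(1+\eps)\Lip(f,t_k)\,\|x\|\qquad\Big(x\in\spn\bigcup_{n\ge k}E_n\Big).
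\end{equation}
With $k=1$, this shows that $R$ extends to a lifting of norm at most $1+\eps$.

Each $y_i$, viewed as a function on $X$, takes finitely many values on $K$. So it is locally constant on $K$ and belongs to $\lip_0(K)$. By density, $\beta^*y=y|_K\in\lip_0(K)$ for all $y\in Y$. Since $Y$ norms $X$, the criterion of \cite{AGPP} recalled in the introduction shows that $K$ is purely $1$-unrectifiable.

Finally, let $f\in\lip_0(K)$. The span in \eqref{tail} is dense in $\ker P_{m_{k-1}}$. So, by the Hahn--Banach theorem, the distance from $R^*f$ to $\spn\{y_i:\ i\le m_{k-1}\}$ is at most $(1+\eps)\Lip(f,t_k)$, which tends to $0$. Hence $R^*$ maps $\lip_0(K)$ into $Y$. As $R^*\beta^*y=y$ for $y\in Y$, the last assertion follows.
\end{proof}

\section{Approximation property and free spaces over snowflakes}\label{snow}

The set $K$ in Theorem \ref{pu} cannot in general be a snowflake. Indeed, by \cite[Proposition 2.1]{Co}, $\F(M^\alpha)$ has finite cotype for every $M$ and every $\alpha<1$. So it does not contain $(\sum_n\ell_\infty^n)_{\ell_1}$, which is the dual of a subspace of $c_0$. The failure of the AP nevertheless survives snowflaking.

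\begin{Theorem}\label{holder}
There is a purely $1$-unrectifiable Cantor set $K$ such that, for every $\alpha\in(0,1]$, both $\F(K^\alpha)$ and $\lip_0(K^\alpha)$ fail the approximation property.
\end{Theorem}

We use the trace argument of P.~Enflo \cite{E}, in a random form inspired by A.~M.~Davie \cite{Dv}. The new point is to apply Proposition \ref{discrete} with truncated Gaussian densities. This controls the terms of the trace in total variation as well as in $\F(K)$, and the two estimates can be interpolated.

Let $E_n$ be a Euclidean space of dimension $2^n$, for $n\ge1$. Let $X_0$ be the algebraic orthogonal sum of these spaces, with scalar product $(\cdot,\cdot)$ and norm $|\cdot|$, and let $Q_n$ be the orthogonal projection onto $E_n$. Put
$$G_n=E_n+E_{n+1},\qquad A_n=Q_n-\tfrac12Q_{n+1}.$$
The operator $A_n$ is symmetric, has Euclidean norm one and range $G_n$, and its trace is zero.

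\begin{Lemma}\label{random}
There are a constant $C$ and orthonormal bases $(g_{n,i})_{i\le3\cdot2^n}$ of the spaces $G_n$ such that $|(A_ng_{n,i},g_{m,j})|\le C2^{-n/3}$ for all $n,i,m,j$.
\end{Lemma}

\begin{proof}
By L\'evy's concentration inequality (see \cite{MS}), there is $c>0$ with the following property. If $F$ is a $2$-Lipschitz function of mean zero on the unit sphere of a Euclidean space of dimension $D\ge2$, then $\mathbb P(|F|>t)\le2e^{-cDt^2}$.

Choose the bases independently and uniformly at random. The scalar product in the statement vanishes unless $|m-n|\le1$. If $(m,j)=(n,i)$, we apply the inequality to $F(g)=(A_ng,g)$, which has mean zero on the sphere of $G_n$ because $A_n$ has trace zero. Otherwise we condition on $g_{n,i}$. Then $g_{m,j}$ is uniform on the unit sphere of $G_m$ if $m\ne n$, and of $G_n\cap g_{n,i}^\perp$ if $m=n$, and we apply the inequality to a linear function. In all cases $D\ge2^n$. For each $n$ there are at most $32\cdot4^n$ pairs to consider. So the probability that some inequality fails is at most $\sum_n64\cdot4^n\exp(-cC^22^{n/3})$, which is less than $1$ for large $C$.
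\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
For $x\in X_0$, define
$$y_{n,i}(x)=2^{-n}(A_ng_{n,i},x),\qquad\|x\|=\max_{n,i}|y_{n,i}(x)|.$$
Since $A_nx=2^n\sum_iy_{n,i}(x)g_{n,i}$, we have
\begin{equation}\label{Qn}
|Q_nx|\le|A_nx|\le\sqrt3\;2^{3n/2}\max_i|y_{n,i}(x)|.
\end{equation}
Thus $\|\cdot\|$ is a norm, and the $Q_n$ extend to bounded projections on the completion $X$ of $(X_0,\|\cdot\|)$. The functionals $y_{n,i}$ and $(v,\cdot)$, $v\in X_0$, extend to $X$ as well, and \eqref{Qn} holds on $X$. Lemma \ref{random} gives
\begin{equation}\label{small}
\|g_{n,i}\|\le3C\,2^{-4n/3}.
\end{equation}

We first build $K$. On $E_n$, the function $N_n(x)=2^n\|x\|$ is the maximum of the absolute values of at most $5\cdot2^n$ linear forms of Euclidean norm at most $1$, namely the $2^ny_{m,i}$ with $m\in\{n-1,n\}$. So $N_n$ is $1$-Lipschitz for $|\cdot|$. If $\omega_n$ is the standard Gaussian density of $E_n$, then
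$$\int_{\{N_n>4n\}}\omega_n\le10\cdot2^ne^{-8n^2}\le\frac12.$$
Let $\chi_n=\min\{1,(5n-N_n)_+\}$ and $p_n=\chi_n\omega_n/\int\chi_n\omega_n$. This is a Lipschitz probability density supported in $r_nB_{E_n}$, where $r_n=5n2^{-n}$ and the ball is that of $\|\cdot\|$. For $h\in E_n$,
\begin{equation}\label{TV}
\|\partial_hp_n\|_{L_1}\le2\int\big(|h|+|(h,x)|\big)\,\omega_n(x)\,dx\le4|h|.
\end{equation}
Let $K$ and $R$ be given by Proposition \ref{discrete} with $\eta=1$. The functions $(v,\cdot)$, $v\in X_0$, are locally constant on $K$, so they belong to $\lip_0(K^\alpha)$ for every $\alpha\in(0,1]$. Among them are the $y_{n,i}$, which define the norm of $X$. Hence $K$ is purely $1$-unrectifiable.

Now fix $\alpha\in(0,1]$. The function $y_{n,i}$ is $1$-Lipschitz on $K$. It depends only on $Q_nx$ and $Q_{n+1}x$, so
\begin{equation}\label{sup}
\sup_K|y_{n,i}|\le2r_n+2r_{n+1}\le20n2^{-n}.
\end{equation}
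It follows that
\begin{equation}\label{fun}
\|y_{n,i}\|_{\Lip_0(K^\alpha)}\le(40n2^{-n})^{1-\alpha}.
\end{equation}
Next, put $t=2^{-4n/3}$. By (b) and \eqref{TV} we have $\|Rg_{n,i}\|_1\le8$, and by (c) and \eqref{small} we have $\|Rg_{n,i}\|_{\F(K)}\le6Ct$. If $f$ is $1$-Lipschitz on $K^\alpha$, then
$$f_t(x)=\min_{y\in K}\big(f(y)+t^{\alpha-1}\|x-y\|\big)$$
is $t^{\alpha-1}$-Lipschitz on $K$, and $0\le f-f_t\le t^\alpha$. Writing $f=f_t+(f-f_t)$ and recalling that $Rg_{n,i}$ has mass zero, we obtain
\begin{equation}\label{vec}
\|Rg_{n,i}\|_{\F(K^\alpha)}\le(6C+8)\,2^{-4\alpha n/3}.
\end{equation}
From \eqref{fun} and \eqref{vec} we get the key estimate
\begin{equation}\label{nuclear}
\sum_{n\ge1}\sum_{i\le3\cdot2^n}\|y_{n,i}\|_{\Lip_0(K^\alpha)}\|Rg_{n,i}\|_{\F(K^\alpha)}\le120(6C+8)\sum_{n\ge1}n2^{-\alpha n/3}<\infty.
\end{equation}

For a bounded operator $T$ on $\F(K^\alpha)$, consider the bilinear form $b_T(v,w)=\langle(v,\cdot),TRw\rangle$ on $X_0$. Let
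$$\tau_n(T)=2^{-n}\sum_eb_T(e,e),$$
where $e$ runs over an orthonormal basis of $E_n$. The sum $\sum_gb_T(2^{-n}A_ng,g)$ over an orthonormal basis of $G_n$ does not depend on this basis. We compute it once with a basis of $E_n$ followed by a basis of $E_{n+1}$, and once with $(g_{n,i})_i$. This gives
$$\tau_n(T)-\tau_{n+1}(T)=\sum_i\langle y_{n,i},TRg_{n,i}\rangle.$$
By \eqref{nuclear}, the limit $\tau(T)=\lim_n\tau_n(T)$ exists and has the form
$$\tau(T)=\sum_j\langle f_j,T\gamma_j\rangle,\qquad f_j\in\lip_0(K^\alpha),\quad\gamma_j\in\F(K^\alpha),\quad\sum_j\|f_j\|\,\|\gamma_j\|<\infty,$$
where $f_j$ and $\gamma_j$ do not depend on $T$. So $\tau$ is continuous for the topology of uniform convergence on compact sets \cite[Proposition 1.e.3]{LT1}.

By (a), $b_{Id}(e,e)=(e,\beta Re)=1$ for each unit vector $e$, so $\tau(Id)=1$. Now let $T=\langle f,\cdot\rangle\delta(z)$, with $f\in\Lip_0(K^\alpha)$ and $z\in K$. Then $\tau_n(T)=2^{-n}\langle f,RQ_nz\rangle$. By (b), \eqref{TV}, \eqref{Qn} and \eqref{sup},
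$$|\tau_n(T)|\le4\cdot2^{-n}\|f\|_\infty|Q_nz|\le80\sqrt3\,\|f\|_\infty\,n2^{-n/2}\longrightarrow0.$$
These operators span a norm dense subspace of the finite rank operators. Thus $\tau$ vanishes on all finite rank operators, and $\F(K^\alpha)$ fails the AP.

Finally, $K^\alpha$ is purely $1$-unrectifiable, so $\lip_0(K^\alpha)^*=\F(K^\alpha)$. For a bounded operator $S$ on $\lip_0(K^\alpha)$ we have $\tau(S^*)=\sum_j\langle Sf_j,\gamma_j\rangle$. This functional of $S$ is again continuous for uniform convergence on compact sets. It equals $1$ at the identity and $0$ at every finite rank operator. So $\lip_0(K^\alpha)$ fails the AP too.
\end{proof}

\section{Approximation property and Hausdorff dimension}\label{dim}

We now show that the Cantor sets of the previous sections cannot be of finite Hausdorff dimension.

\begin{Theorem}\label{BAP}
Let $K$ be a compact metric space of finite Hausdorff dimension $\dim_HK$. Then $\F(K)$ has the $(1+2\dim_HK)$-BAP. In particular, $\F(K)$ has the MAP if $\dim_HK=0$.
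\end{Theorem}

This contains Dalet's theorem on the MAP for countable compact spaces \cite{Da}, and the compact case of the theorem of \cite{LP} on doubling spaces. It also shows that the assumption on $\varphi$ in Theorems \ref{iso} and \ref{pu} cannot be weakened.

\begin{Corollary}
For a dimension function $\varphi$, the following are equivalent.

(i) $\varphi$ is rapid.

(ii) Every separable Banach space is isometric to a $1$-complemented subspace of $\F(K)$, for some $\Hs^\varphi$-null Cantor set $K$.

(iii) $\F(K)$ fails the AP for some purely $1$-unrectifiable $\Hs^\varphi$-null Cantor set $K$.

(iv) $\F(K)$ fails the BAP for some $\Hs^\varphi$-null compact metric space $K$.
\end{Corollary}

\begin{proof}
Theorems \ref{iso} and \ref{pu}, with the existence of a subspace of $c_0$ failing the AP, show that (i) implies (ii) and (iii), and that each of these implies (iv). If (i) fails, there are $c,s>0$ with $\varphi(t)\ge ct^s$ near $0$. Then every $\Hs^\varphi$-null space has dimension at most $s$, and (iv) fails by Theorem \ref{BAP}.
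\end{proof}

\begin{proof}[Proof of Theorem \ref{BAP}]
We use a random partition by balls, a method that comes from \cite{B,CKR} and was applied to Lipschitz extension in \cite{LN}. The specific feature here is that the radii follow power laws and the largest ball has priority.

Fix $s>\dim_HK$ and $\eta>0$. By compactness, $K$ is covered by finitely many open balls $B(x_i,r_i)$ with $\sum r_i^s\le\eta$. Let $\rho_i$ be independent random variables with
$$\mathbb P(\rho_i>u)=(r_i/u)^s\qquad(u\ge r_i).$$
Almost surely they are distinct and $\rho_i>r_i$ for all $i$. For $x\in K$, let $\pi(x)=x_i$, where $i$ maximizes $\rho_i$ among the indices such that $d(x,x_i)<\rho_i$. We claim that
\begin{equation}\label{expect}
\mathbb E\,d(\pi(x),\pi(y))\le(1+2s)\,d(x,y)\qquad(x,y\in K).
\end{equation}

Fix $x\ne y$, and put $\Delta=d(x,y)$ and $a_i=\max\{r_i,\min\{d(x,x_i),d(y,x_i)\}\}$. Call $i$ \emph{active} if $\rho_i>a_i$. Almost surely, this means that $B(x_i,\rho_i)$ meets $\{x,y\}$. Let $\Omega_i$ be the event that $i$ is the active index with the largest radius. These events form a partition, up to a null set.

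Fix $i$ and condition on $(\rho_j)_{j\ne i}$. Let $b$ be the maximum of $a_i$ and of the radii $\rho_j$ of the active indices $j\ne i$. Then $\Omega_i=\{\rho_i>b\}$ and $b\ge r_i$. Given $\Omega_i$, the event $\{\rho_i\le b+\Delta\}$ therefore has conditional probability
$$1-(1+\Delta/b)^{-s}\le s\Delta/b.$$
If $\rho_i>b+\Delta$, then $B(x_i,\rho_i)$ contains both points, and $\pi(x)=\pi(y)=x_i$. Suppose that $b<\rho_i\le b+\Delta$ and, by symmetry, that $d(x,x_i)\le d(y,x_i)$. Then $\pi(x)=x_i$ and $d(x,x_i)\le b$. Either $\pi(y)=x_i$, or $\pi(y)=x_j$ for an active index $j\ne i$, in which case $d(y,x_j)<\rho_j\le b$. In both cases $d(\pi(x),\pi(y))\le\Delta+2b$. So the conditional expectation of $d(\pi(x),\pi(y))$, given $(\rho_j)_{j\ne i}$ and $\Omega_i$, is at most $\Delta+2b\cdot s\Delta/b$. This proves \eqref{expect}.

By \eqref{expect}, the formula
$$T_\eta\delta(x)=\mathbb E\big(\delta(\pi(x))-\delta(\pi(0))\big)$$
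defines a finite rank operator on $\F(K)$ of norm at most $1+2s$. For $t>0$ we have $\mathbb P(\max_i\rho_i>t)\le\eta t^{-s}$, and hence
$$\|T_\eta\delta(x)-\delta(x)\|\le2\sup_{z\in K}\mathbb E\,d(z,\pi(z))\le2t+2\eta t^{-s}\diam K.$$
Thus $T_\eta\to Id$ on $\delta(K)$ as $\eta\to0$. The operators being uniformly bounded, the convergence is uniform on compact subsets of $\F(K)$. So $\F(K)$ has the $(1+2s)$-BAP for every $s>\dim_HK$. Rescaling the operators and letting $s$ decrease to $\dim_HK$ gives the result.
\end{proof}

\noindent{\bf Remark.} Compactness is needed in Theorem \ref{BAP}. The example of \cite{O} is countable, hence of Hausdorff dimension zero, and its free space fails the BAP.

\end{document}
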